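\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newtheorem{statement}[thm]{Statement}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\swap}{\mathsf{swap}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polynomial Bounds in the Inverse Theorem for $3$-wise Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove an inverse theorem with polynomial bounds for $3$-wise correlations over every pairwise connected distribution $\mu$. If $1$-bounded functions $f,g,h$ satisfy
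\[
\Big|\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)]\Big|\geq\eps,
\]
then $f$ has correlation $\eps^{O_\mu(1)}$ with $L(x)\prod_i\chi_i(\sigma(x_i))$, where $\sigma$ comes from an Abelian embedding of $\mu$, the $\chi_i$ are characters, and $L$ has $2$-norm $1$ and degree $O_\mu(\log(1/\eps))$. Both bounds are optimal up to the implied constants. The previous bounds on the correlation were exponentially small when $\mu$ has no embedding into $(\Z,+)$, and doubly exponentially small in general. The theorem extends to $k$-ary distributions whose $(k-1)$-ary marginals have no Abelian embeddings, where it replaces tower-type bounds.

The main ingredient is a polynomial inverse theorem for the swap norm. As an application, we show that subsets of $\mathbb{F}_p^n$ with no restricted $3$-term progression have density $O_p((\log\log n)^{-c_p})$.
\end{abstract}

\section{Introduction}
\subsection{Studying Correlations with Respect to a Distribution}
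Let $\mu$ be a distribution over $\Sigma_1\times\dots\times\Sigma_k$, where the alphabets are finite and every symbol occurs with positive probability. For $f_j\colon\Sigma_j^n\to\C$, put
\[
\Lambda(f_1,\dots,f_k)=\E_{(x^1,\dots,x^k)\sim\mu^{\otimes n}}\big[f_1(x^1)\cdots f_k(x^k)\big].
\]
The inverse problem for $\mu$ asks which $1$-bounded functions can satisfy
\begin{equation}\label{eq:corr}
|\Lambda(f_1,\dots,f_k)|\geq\eps .
\end{equation}
It arises in the approximability of satisfiable constraint satisfaction problems, in parallel repetition and in additive combinatorics; see the survey~\cite{Survey}. Low-degree functions are one source of solutions, and Mossel~\cite{Mossel} showed that for connected $\mu$ they are the only one. A second source was identified by Bhangale, Khot and Minzer~\cite{BKM1}.

\begin{definition}
An Abelian embedding of $\mu$ into $(H,+)$ is a tuple of maps $\sigma_j\colon\Sigma_j\to H$ with $\sum_j\sigma_j(a_j)=0$ for all $a\in\supp(\mu)$. It is trivial if every $\sigma_j$ is constant. We call $\mu$ embedding-free if all of its Abelian embeddings are trivial.
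\end{definition}

Given an embedding and characters $\chi_1,\dots,\chi_n\in\widehat H$, the functions $f_j(x)=\prod_i\chi_i(\sigma_j(x_i))$ have $\Lambda=1$. We consider the following class of distributions, in which $\mu_{-j}$ denotes the marginal of $\mu$ on all coordinates except the $j$th.

\begin{definition}
For $k\geq3$, we call $\mu$ marginally embedding-free if $\mu_{-1},\dots,\mu_{-k}$ are embedding-free.
\end{definition}

A distribution on two coordinates is embedding-free exactly when its support is a connected bipartite graph. So for $k=3$ this is the class of \emph{pairwise connected} distributions. An embedding of a marginal extends to $\mu$ by zero maps, so marginals of embedding-free distributions are embedding-free. In particular, the class contains all embedding-free distributions.

Three earlier results show, in different generality, that~\eqref{eq:corr} forces $f_1$ to have correlation $\delta$ with a product function times a function of degree $d$.
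\begin{enumerate}
\item Bhangale, Khot and Minzer~\cite{BKM4} treat pairwise connected $3$-ary distributions with no non-trivial embedding into $(\Z,+)$. They obtain $d=\eps^{-O(1)}$ and $\delta=\exp(-\eps^{-O(1)})$, and their product function consists of characters of a finite group.
\item Bhangale, Khot, Liu and Minzer~\cite{BKLM6} remove the assumption about $(\Z,+)$. They obtain $d=\exp(\eps^{-O(1)})$ and $\delta=\exp(-\exp(\eps^{-O(1)}))$, with an unspecified product function. They raise the possibility that $\delta=\eps^{O(1)}$ is true.
\item The same authors~\cite{BKLM7} treat pairwise connected $k$-ary distributions for which $\mu_{-k}$ is embedding-free, and show that no product function is needed if $\mu$ itself is embedding-free. Their bounds are towers of exponentials of height $k^{O(k)}$.
\end{enumerate}

\subsection{Main Results}
\subsubsection{The Stability Result}
We write $\Stab_{1/2}(g)=\sum_{\ell}2^{-\ell}\|g^{=\ell}\|_2^2$ for the noise stability of $g$, where $g^{=\ell}$ is its part of degree $\ell$. Functions on $\Sigma_j^n$ are always considered under the measure $\mu_j^{\otimes n}$.

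\begin{thm}\label{thm:main}
For all $k\geq3$, $m\in\mathbb{N}$ and $\alpha>0$ there is $C\geq 1$ with the following property. Let $\mu$ be a distribution over $\Sigma_1\times\dots\times\Sigma_k$ such that:
\begin{enumerate}
\item every atom has probability at least $\alpha$, and $|\Sigma_j|\leq m$ for all $j$;
\item $\mu$ is marginally embedding-free (for $k=3$: pairwise connected).
\end{enumerate}
Then $\mu$ has an embedding $(\sigma_1,\dots,\sigma_k)$ into a finitely generated Abelian group $H$ for which the following holds. For all $n$, all $\eps\in(0,1]$ and all $1$-bounded $f_1,\dots,f_k$ satisfying~\eqref{eq:corr}, there are $\chi_1,\dots,\chi_n\in\widehat H$ such that $P(x)=\prod_i\chi_i(\sigma_1(x_i))$ satisfies
\begin{equation}\label{eq:main}
\Stab_{1/2}(f_1\overline P)\geq\eps^{C}.
\end{equation}
If $\eps\leq1/2$, there is also $L\colon\Sigma_1^n\to\C$ with $\|L\|_2=1$ such that
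\[
\deg(L)\leq C\log(1/\eps),\qquad\qquad|\ip{f_1}{L\cdot P}|\geq\eps^{C}.
\]
Furthermore, if $\mu$ has no non-trivial embedding into $(\Z,+)$, then $|H|$ is bounded in terms of $k$ and $m$. If $\mu$ is embedding-free, then $H=\{0\}$ and $P\equiv1$.
\end{thm}

For $k=3$, this gives the conclusion of the main theorem of~\cite{BKM4} under the weaker hypothesis of~\cite{BKLM6}, with logarithmic degree and polynomial correlation. For embedding-free distributions of any arity, it makes the main theorem of~\cite{BKLM7} polynomial. It also gives a polynomial local inverse theorem: by~\eqref{eq:main} and~\eqref{eq:restrict} below, fixing a random half of the coordinates of $f_1$ leaves, with probability at least $\eps^C/2$, a function that has correlation at least $\eps^C/2$ with a product function.

Only the value of $C$ can be improved. The functions $f_1\equiv\eps$ and $f_2\equiv\dots\equiv f_k\equiv1$ show that the correlation cannot exceed $\eps$. For the degree, let $x,y,z$ be uniform signs with $\E[xy]=1/2$ and with $z$ independent of $(x,y)$. This distribution is embedding-free, so $P$ must be constant. The functions $\prod_{i\leq d}x_i$, $\prod_{i\leq d}y_i$ and $1$ have $\Lambda=2^{-d}$, while the first is orthogonal to all functions of degree less than $d$.

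For $k\geq4$ we do not treat all pairwise connected distributions. That class includes $k$-term progressions, for which polynomial phases of higher degree are solutions of~\eqref{eq:corr}.

\subsubsection{The Inverse Theorem for the Swap Norm}
Let $V$ be a finite-dimensional complex Hilbert space, and let $\Pi$ be the orthogonal projection of $V\otimes V$ onto the symmetric tensors. For $f\in V^{\otimes n}$, define
\[
\swap(f)=\|\Pi^{\otimes n}(f\otimes f)\|^2,
\]
where the $i$th copy of $\Pi$ acts on the $i$th coordinates of the two copies of $f$. For $V=L_2(\Sigma)$, this is the fourth power of the swap norm of~\cite{BKLM6}. For unit vectors, it is the acceptance probability of the quantum product test of Harrow and Montanaro~\cite{HM}.

Given unit vectors $v_1,\dots,v_n\in V$, we define the noise operator centered at $v=v_1\otimes\dots\otimes v_n$ and the corresponding stability by
\[
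\T_{\lambda,v}=\bigotimes_{i=1}^n\big(\lambda\,\Id+(1-\lambda)v_iv_i^*\big),\qquad\Stab_\lambda(f;v)=\ip{\T_{\lambda,v}f}{f}.
\]

\begin{thm}\label{thm:swap}
For every $V$, every $n$ and every $f\in V^{\otimes n}$ with $\|f\|\leq1$,
\[
\swap(f)^3\;\leq\;\max_{v}\Stab_{3/4}(f;v)\;\leq\;\swap(f)^{1/6}.
\]
\end{thm}

The inverse theorem for the swap norm in~\cite{BKLM6} requires bounded functions, passes to a random restriction, and loses exponentially. The analyses of the product test in~\cite{HM,SW,BJW} concern the overlap of $f$ with a single product vector. That overlap can tend to $0$ while $\swap(f)$ stays bounded below~\cite{BKLM6}, which is why Theorem~\ref{thm:swap} measures the weight of $f$ in a neighbourhood of $v$.

\subsection{An Application to Extremal Combinatorics}
For $Q\subseteq\Sigma^k$, call $A\subseteq\Sigma^n$ \emph{$Q$-free} if there are no $x^1,\dots,x^k\in A$, not all equal, with $(x^1_i,\dots,x^k_i)\in Q$ for all $i$.

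\begin{thm}\label{thm:app}
Let $k\geq3$ and $|\Sigma|\geq2$. Suppose that $Q\subseteq\Sigma^k$ contains all constant tuples and that the uniform distribution on $Q$ is marginally embedding-free. Then there are $K,c>0$ such that, for $n\geq3$, every $Q$-free subset of $\Sigma^n$ has density at most $K(\log\log n)^{-c}$.
\end{thm}

For an odd prime $p$, the set $Q=\{(x,x+a,x+2a):x\in\mathbb{F}_p,\ a\in\{0,1\}\}$ is pairwise connected. The theorem therefore bounds subsets of $\mathbb{F}_p^n$ with no progression $x,x+a,x+2a$ where $0\neq a\in\{0,1\}^n$. The previous bound was $O((\log\log\log n)^{-c})$~\cite{BKLM6}; see~\cite{Counting} for a recent account. Exponentially small bounds are known when the entries of $a$ may range over about half of $\mathbb{F}_p$~\cite{CFP}.

\subsection{High Level Overview of the Proof of Theorem~\ref{thm:main}}
The arguments of~\cite{BKM4,BKLM6} first find structure in random restrictions, and then assemble it using a direct product theorem. Our proof finds one global product function directly.

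\paragraph{Step 1: Passing to three copies.}
Cauchy--Schwarz turns the two-copy quantity $\swap(f)$ into a three-copy quantity, and we bound the latter by induction on $n$. Induction along the Schmidt decomposition of one coordinate appears in~\cite{SW} and in the $99\%$ regime of~\cite{BKLM6}. The new point is that two copies serve as an auxiliary vector that may change during the induction, while the bound is linear in the third copy. The inductive step then reduces to an operator inequality on $V^{\otimes3}$ that loses nothing. This is Section~\ref{sec:swap}.

\paragraph{Step 2: From correlation to the swap norm.}
We use the path trick of~\cite{BKM1,BKM4}, and induct on the arity through a diagonal copy of $\mu_{-k}$ as in~\cite{BKLM7}. This shows that two correlated restrictions of $f_1$ pass the swap test together. We then remove the restrictions. Hypercontractivity makes them independent, much as small-set expansion does in~\cite{BKM4}; it applies here because the swap form is a sum of products of non-negative functions. A doubling inequality then raises the fraction of swapped coordinates to $1/2$. This is Section~\ref{sec:toswap}.

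\paragraph{Step 3: From product functions to embeddings.}
We replace the functions by product functions one at a time, as in~\cite{BKLM7}, using the dual function technique known as stashing~\cite{Manners}. The resulting product function is close to an embedding function, and moving it there costs only a power of $\eps$. This is Section~\ref{sec:embed}.

\section{Preliminaries}
\paragraph{Notations.}
Inner products are linear in the first argument, and $vv^*$ is the operator $g\mapsto\ip gv v$. We write $A\preceq B$ if $B-A$ is positive semi-definite (PSD). Inequalities between PSD operators are preserved by tensor products. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\ip{B^tf}{f}\geq\ip{Bf}{f}^t\qquad\text{for }B\succeq0,\ \|f\|\leq1,\ t\geq1.
\end{equation}
The notation $J\subseteq_p[n]$ means that each element is put in $J$ independently with probability $p$. We write $f_{\overline J\to z}$ for $f$ with the coordinates outside $J$ fixed to $z$. A function is \emph{unimodular} if all its values have absolute value $1$. A unimodular product function is $u(x)=\prod_iu_i(x_i)$ with each $u_i$ unimodular. The letters $C\geq1$ and $c>0$ denote constants that depend only on $k,m,\alpha$ and may change between occurrences.

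\subsection{Noise Operators Centered at a Product Function}
Let $V=L_2(\Sigma,\nu)$. When $v\equiv1$ we recover the usual noise operator and stability, denoted by $\T_\lambda$ and $\Stab_\lambda(f)$. For a unimodular product function $u$ we have $\Stab_\lambda(f;u)=\Stab_\lambda(f\overline u)$. Put $v_J=\prod_{i\in J}v_i$ and $f^J(z)=\ip{f_{\overline J\to z}}{v_J}$. Expanding the tensor product gives
\begin{equation}\label{eq:restrict}
\T_{\lambda,v}f(x)=\E_{J\subseteq_{1-\lambda}[n]}\big[v_J(x_J)f^J(x_{\overline J})\big],\qquad\Stab_\lambda(f;v)=\E_{J\subseteq_{1-\lambda}[n]}\|f^J\|_2^2 .
\end{equation}
The next two statements hold for any $V$. The first follows from~\eqref{eq:jensen}, since $\T_{\lambda,v}$ is increasing in $\lambda$ and $(\T_{\lambda,v})^t=\T_{\lambda^t,v}$.

\begin{fact}\label{fact:rate}
If $\|f\|\leq1$, $t\geq1$ and $\lambda^t\leq\lambda'\leq 1$, then $\Stab_{\lambda'}(f;v)\geq\Stab_\lambda(f;v)^t$.
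\end{fact}

For unit vectors $u,v\in V$, define $D(u,v)=1-|\ip uv|^2$. Note that $D(u,v)\leq\|u-v\|^2$.

\begin{lemma}\label{lem:move}
Let $u=\bigotimes u_i$ and $v=\bigotimes v_i$ be products of unit vectors, let $\|f\|\leq1$, and let $\lambda\leq3/4$. Then
\[
\Stab_{1/2}(f;u)\geq\Big(e^{-2\sum_iD(u_i,v_i)}\,\Stab_\lambda(f;v)\Big)^6.
\]
\end{lemma}
\begin{proof}
Fix $i$ and put $D=D(u_i,v_i)$. Write $g\in V$ as $g_1+g_2$, with $g_1$ parallel and $g_2$ orthogonal to $u_i$. By Cauchy--Schwarz,
\[
|\ip g{v_i}|^2\leq\big(\|g_1\|+\sqrt D\|g_2\|\big)^2\leq(1+2D)\big(\|g_1\|^2+\tfrac12\|g_2\|^2\big).
\]
Thus $v_iv_i^*\preceq(1+2D)(\frac12\Id+\frac12u_iu_i^*)$, and so $\frac34\Id+\frac14v_iv_i^*\preceq e^{2D}(\frac78\Id+\frac18u_iu_i^*)$. Take the tensor product over $i$, and apply Fact~\ref{fact:rate} with $(7/8)^6\leq1/2$.
\end{proof}

\subsection{Some Markov Chain Lemmas}
The following fact is standard; see~\cite{Mossel}.

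\begin{fact}\label{fact:gap}
Let $\pi$ be a distribution over $\Sigma\times\Gamma$ with connected support, with atoms of probability at least $\beta$, and with $|\Sigma|\leq m$. There is $\lambda=\lambda(m,\beta)<1$ such that for all $n$ and $f\colon\Sigma^n\to\C$, the function $\mathcal Ef(y)=\E_{\pi^{\otimes n}}[f(x)\mid y]$ satisfies $\|\mathcal Ef\|_2\leq\|\T_\lambda f\|_2$.
\end{fact}
\begin{proof}
Let $n=1$, and let $f$ have mean $0$ and norm $1$. Two values of $f$ differ by at least $1$. By connectivity, some two symbols with a common neighbour have values that differ by at least $1/m$. Sampling $x,x'$ independently given $y$, we get
\[
1-\|\mathcal Ef\|_2^2=\tfrac12\E|f(x)-f(x')|^2\geq\beta^2/(2m^2)=:1-\lambda^2.
\]
As $\mathcal E^*\mathcal E$ is self-adjoint and fixes constants, $\mathcal E^*\mathcal E\preceq\T_\lambda^2$. This inequality tensorizes.
\end{proof}

We use the General Hypercontractivity Theorem~\cite[Chapter 10]{OD} in the following form. If all atoms of $\nu$ have probability at least $\beta$, $q>2$, and $0\leq\lambda\leq(q-1)^{-1/2}\beta^{1/2-1/q}$, then $\|\T_\lambda G\|_2\leq\|G\|_{q/(q-1)}$ for all real functions $G$ on $(\Sigma^n,\nu^{\otimes n})$.

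\begin{lemma}\label{lem:hyper}
Let $\pi$ be a distribution over $\Sigma^2$ with both marginals equal to $\nu$ and with $\pi(a,b)\geq\beta$ for all $a,b$. There is $\theta=\theta(\beta)\in(0,1)$ such that for all $n$ and $G\colon\Sigma^n\to\mathbb{R}$,
\[
\E_{(z,z')\sim\pi^{\otimes n}}[G(z)G(z')]\leq\|G\|_1^{\theta}\|G\|_2^{2-\theta}.
\]
\end{lemma}
\begin{proof}
By Cauchy--Schwarz and Fact~\ref{fact:gap}, the left side is at most $\|\T_\lambda G\|_2\|G\|_2$ for some $\lambda=\lambda(\beta)<1$. Taking $q$ close enough to $2$ in the hypercontractive inequality gives $\|\T_\lambda G\|_2\leq\|G\|_r$ for some $r=r(\beta)\in(1,2)$. Finally, $\|G\|_r\leq\|G\|_1^\theta\|G\|_2^{1-\theta}$ with $\theta=2/r-1$.
\end{proof}

\subsection{The Swap Form}
Let $\mathsf X$ exchange the two factors of $V\otimes V$, so that $\Pi=(\Id+\mathsf X)/2$. For $f\in V^{\otimes n}$ and $J\subseteq[n]$, let $M_J$ be the partial trace of $ff^*$ over the coordinates outside $J$. This is a PSD operator on $V^{\otimes J}$ with trace $\|f\|^2$. Expanding in a basis shows that $\tr(M_J^2)=\ip{\mathsf X_J(f\otimes f)}{f\otimes f}$, where $\mathsf X_J$ applies $\mathsf X$ in the coordinates of $J$. Define
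\begin{equation}\label{eq:phi}
\phi_f(p)=\E_{J\subseteq_p[n]}\tr(M_J^2)=\big\langle((1-p)\Id+p\mathsf X)^{\otimes n}(f\otimes f),f\otimes f\big\rangle .
\end{equation}
Then $\phi_f(1/2)=\swap(f)$. Since $(1-p)\Id+p\mathsf X=\Pi+(1-2p)(\Id-\Pi)$, the function $\phi_f$ is non-increasing on $[0,1/2]$.

Let $\{e_a\}$ be an orthonormal basis of $V$, and let $w=\sum_aw_ae_a$, where the $w_a$ are independent uniform fourth roots of unity. The expectation of $w_aw_b\overline{w_cw_d}$ is $1$ if $\{a,b\}=\{c,d\}$ as multisets, and $0$ otherwise. Hence
\begin{equation}\label{eq:phase}
\E_w\big[(ww^*)^{\otimes2}\big]=2\Pi-\sum_a(e_ae_a^*)^{\otimes2}.
\end{equation}

\section{The Swap Norm: Proof of Theorem~\ref{thm:swap}}\label{sec:swap}
\subsection{Passing to Three Copies}
On $V^{\otimes3}$, let $\Pi_{12}$ and $\Pi_{13}$ apply $\Pi$ to the indicated factors, and let $\Pi_{123}$ be the projection onto the fully symmetric tensors. Define
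\[
R=\Pi_{12}\Pi_{13}\Pi_{12}\succeq0 .
\]
We have $\Pi_{123}=\frac13(\Id+\mathsf X_{13}+\mathsf X_{23})\Pi_{12}$. Multiplying on the left by $\Pi_{12}$ gives $3\Pi_{123}=\Pi_{12}+2\Pi_{12}\mathsf X_{13}\Pi_{12}$, and therefore
\begin{equation}\label{eq:R}
R=\tfrac14\Pi_{12}+\tfrac34\Pi_{123}.
\end{equation}
We let $R^{\otimes n}$ act on three copies of $V^{\otimes n}$, coordinate by coordinate.

\begin{lemma}\label{lem:three}
If $\|f\|=1$, then $\ip{R^{\otimes n}f^{\otimes3}}{f^{\otimes3}}\geq\swap(f)^3$.
\end{lemma}
\begin{proof}
Put $s=\swap(f)$, $\psi=\Pi^{\otimes n}(f\otimes f)$, $y=\Pi_{12}^{\otimes n}f^{\otimes3}$ and $y'=\Pi_{13}^{\otimes n}f^{\otimes3}$. In an orthonormal basis of $V^{\otimes n}$ we have $y_{abc}=\psi_{ab}f_c$ and $y'_{abc}=\psi_{ac}f_b$. So
\[
\ip y{y'}=\sum_a\Big|\sum_b\psi_{ab}\overline{f_b}\Big|^2\geq|\ip\psi{f\otimes f}|^2=s^2 .
\]
The vector $y'$ is fixed by $\Pi_{13}^{\otimes n}$ and $\|y'\|^2=s$. By Cauchy--Schwarz, $s^4\leq s\|\Pi_{13}^{\otimes n}y\|^2=s\ip{R^{\otimes n}f^{\otimes3}}{f^{\otimes3}}$.
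\end{proof}

\subsection{The One-Coordinate Inequality}
For a unit vector $v\in V$, write $\T_v=\frac34\Id+\frac14vv^*$.

\begin{lemma}\label{lem:one}
Let $e_0,e_1,\dots$ be an orthonormal basis of $V$, and let $p_0\geq p_1\geq\dots\geq0$ have sum $1$. For $w\in V$, put $p(w)=\sum_ap_a|\ip w{e_a}|^2$. There are finitely many weights $c_t\geq0$, vectors $w^t$ and unit vectors $v^t$ such that
\[
R\preceq\sum_tc_t\,\big(w^t(w^t)^*\big)^{\otimes2}\otimes\T_{v^t}\qquad\text{and}\qquad\sum_tc_t\,p(w^t)^2\leq1 .
\]
\end{lemma}
\begin{proof}
With $w$ random as in~\eqref{eq:phase}, take the combination
\[
B=\tfrac56\,\E_w\big[(ww^*)^{\otimes2}\big]\otimes\T_{e_0}+\tfrac16\,(e_0e_0^*)^{\otimes2}\otimes\T_{e_0}+\tfrac38\sum_{a\geq1}(e_ae_a^*)^{\otimes2}\otimes\T_{e_a}.
\]
We always have $p(w)=1$, and $p(e_a)=p_a$. As $p_0$ is the largest weight, $1=(\sum_ap_a)^2\geq p_0^2+3\sum_{a\geq1}p_a^2$. Hence
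\[
\sum_tc_t\,p(w^t)^2=\tfrac56+\tfrac16p_0^2+\tfrac38\sum_{a\geq1}p_a^2\leq1 .
\]

It remains to show that $R\preceq B$. Both operators vanish on the kernel of $\Pi_{12}$. The image of $\Pi_{12}$ has the orthonormal basis $\{e_{ab}\otimes e_c\}$, where $e_{aa}=e_a\otimes e_a$ and $e_{ab}=e_{ba}=(e_a\otimes e_b+e_b\otimes e_a)/\sqrt2$ for $a\neq b$. By~\eqref{eq:phase}, $B$ is diagonal in this basis, with the following entries.
\begin{enumerate}
\item On $e_{aa}\otimes e_a$ the entry is $\frac56+\frac16=1$ if $a=0$, and $\frac56\cdot\frac34+\frac38=1$ if $a\geq1$.
\item On $e_{aa}\otimes e_c$ with $c\neq a$ the entry is at least $\frac34$, since the first two factors contribute total weight at least $1$ and $\T_v\succeq\frac34\Id$.
\item On $e_{ab}\otimes e_c$ with $a\neq b$ the entry is at least $\frac56\cdot2\cdot\frac34=\frac54$.
\end{enumerate}
The operator $R$ is block diagonal, with one block for each multiset $\{a,b,c\}$. On the blocks $\{a,a,a\}$ and on the blocks with three distinct indices, $R\preceq\Id\preceq B$. A block $\{a,a,c\}$ with $c\neq a$ has the basis $e_{aa}\otimes e_c$, $e_{ac}\otimes e_a$, and there $\Pi_{123}$ projects onto $(1,\sqrt2)/\sqrt3$. By~\eqref{eq:R}, on this block
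\[
B-R\succeq\begin{pmatrix}3/4&0\\0&5/4\end{pmatrix}-\begin{pmatrix}1/2&\sqrt2/4\\\sqrt2/4&3/4\end{pmatrix}=\frac14\begin{pmatrix}1&-\sqrt2\\-\sqrt2&2\end{pmatrix}\succeq0 .\qedhere
\]
\end{proof}

\subsection{The Inductive Argument}
For a PSD operator $Y$ on $V^{\otimes n}$, define $N(Y)=\max_v\tr(\T_{3/4,v}Y)$, where $v$ ranges over products of unit vectors.

\begin{lemma}\label{lem:induct}
For all $g\in V^{\otimes n}$ and all PSD operators $Y$ on $V^{\otimes n}$,
\[
\tr\big[R^{\otimes n}(gg^*\otimes gg^*\otimes Y)\big]\leq\|g\|^4N(Y).
\]
\end{lemma}
\begin{proof}
For $n=0$ both sides equal $|g|^4Y$. Let $n\geq1$, and assume by homogeneity that $\|g\|=1$. The singular value decomposition across the first coordinate gives $g=\sum_ae_a\otimes g_a$. Here $\{e_a\}$ is an orthonormal basis of $V$, the $g_a\in V^{\otimes(n-1)}$ are pairwise orthogonal, and the numbers $p_a=\|g_a\|^2$ are non-increasing with sum $1$.

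For $w\in V$, let $g[w]=\sum_a\ip{e_a}{w}g_a$ be the contraction of $g$ with $w$ in the first coordinate. By orthogonality, $\|g[w]\|^2=p(w)$. For a unit vector $v\in V$, let $Y[v]$ be the partial trace of $(\T_v^{1/2}\otimes\Id)Y(\T_v^{1/2}\otimes\Id)$ over the first coordinate. It is PSD, and $N(Y[v])\leq N(Y)$, because the maximum defining $N(Y)$ may use $v$ as its first vector.

Apply Lemma~\ref{lem:one} to the first factor of $R^{\otimes n}=R\otimes R^{\otimes(n-1)}$. This is allowed since $R^{\otimes(n-1)}$ and $gg^*\otimes gg^*\otimes Y$ are PSD. With the induction hypothesis we get
\begin{align*}
\tr\big[R^{\otimes n}(gg^*\otimes gg^*\otimes Y)\big]&\leq\sum_tc_t\,\tr\Big[R^{\otimes(n-1)}\Big(\big(g[w^t]g[w^t]^*\big)^{\otimes2}\otimes Y[v^t]\Big)\Big]\\
&\leq\sum_tc_t\,p(w^t)^2N(Y[v^t])\leq N(Y).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
For $\|f\|=1$, the lower bound follows from Lemma~\ref{lem:three} and from Lemma~\ref{lem:induct} with $g=f$ and $Y=ff^*$. Multiplying $f$ by $r\leq1$ multiplies the two sides by $r^{12}$ and $r^2$, so the bound holds for $\|f\|\leq1$. For the upper bound, Fact~\ref{fact:rate} gives
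\[
\Stab_{3/4}(f;v)^3\leq\Stab_{1/2}(f;v)=\E_{J\subseteq_{1/2}[n]}\ip{M_Jv_J}{v_J}\leq\E_J\sqrt{\tr(M_J^2)}\leq\swap(f)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Bounded Functions}
\begin{corollary}\label{cor:unimod}
If $f\colon(\Sigma^n,\nu^{\otimes n})\to\C$ is $1$-bounded, then there is a unimodular product function $u$ with $\Stab_{1/2}(f\overline u)\geq\swap(f)^{162}$.
\end{corollary}
\begin{proof}
Let $\eta=\swap(f)^3$, which we may assume is positive, and take $v$ with $\Stab_{3/4}(f;v)\geq\eta$. Write $v_i=|v_i|u_i$ with $u_i$ unimodular, so that $D(u_i,v_i)=1-\|v_i\|_1^2$. In~\eqref{eq:restrict} we have $|f^J|\leq\prod_{i\in J}\|v_i\|_1$ pointwise. Therefore
\[
\eta\leq\prod_i\big(\tfrac34+\tfrac14\|v_i\|_1^2\big)\leq e^{-\frac14\sum_iD(u_i,v_i)} .
\]
Lemma~\ref{lem:move} now gives $\Stab_{1/2}(f\overline u)\geq(\eta^8\cdot\eta)^6$.
\end{proof}

\section{From Correlation to the Swap Norm}\label{sec:toswap}
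We prove Theorem~\ref{thm:main} by induction on $k$, together with the following statement.

\begin{statement}[$\mathsf A_k$]
For every embedding-free $k$-ary distribution with atoms of probability at least $\alpha$ and alphabets of size at most $m$, all $n$, and all $1$-bounded $f_1,\dots,f_k$, we have $\Stab_{1/2}(f_1)\geq|\Lambda(f_1,\dots,f_k)|^C$.
\end{statement}

For $k=2$, Fact~\ref{fact:gap} gives $|\Lambda(f_1,f_2)|^2\leq\|\T_\lambda f_1\|_2^2=\Stab_{\lambda^2}(f_1)$, so $\mathsf A_2$ follows from Fact~\ref{fact:rate}. For $k\geq3$, $\mathsf A_k$ is a special case of Theorem~\ref{thm:main}. It thus suffices to prove the theorem for a given $k\geq3$ assuming $\mathsf A_{k-1}$, which we assume in this section and the next. The goal of this section is the following lemma.

\begin{lemma}\label{lem:toswap}
Let $\mu$ satisfy the first condition of Theorem~\ref{thm:main}. Suppose that $\mu_{-k}$ is embedding-free and that the marginal $\mu_{1,k}$ has connected support. If $1$-bounded functions satisfy~\eqref{eq:corr}, then $\swap(f_1)\geq\eps^C$.
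\end{lemma}

Together with Corollary~\ref{cor:unimod}, this also gives polynomial bounds for the product function theorem of~\cite{BKLM7} under its own hypotheses. In this section we write $f=f_1$, $\Sigma=\Sigma_1$, $\nu=\mu_1$ and $\beta=\alpha^{2m}/2$.

\subsection{The Path Trick}
For $K\subseteq[n]$ and $z,z'\in\Sigma^{\overline K}$, define
\[
\kappa_K(z,z')=\big\|\Pi^{\otimes K}\big(f_{\overline K\to z}\otimes f_{\overline K\to z'}\big)\big\|^2,
\]
where the restrictions are viewed as elements of $L_2(\Sigma,\nu)^{\otimes K}$.

\begin{lemma}\label{lem:path}
In the setting of Lemma~\ref{lem:toswap}, there is a distribution $\pi$ over $\Sigma^2$, with both marginals $\nu$ and with $\pi(a,b)\geq\beta$ for all $a,b$, such that
\[
\E_{K\subseteq_\beta[n]}\ \E_{(z,z')\sim\pi^{\overline K}}\kappa_K(z,z')\geq\eps^C.
\]
\end{lemma}
\begin{proof}
Define $A\colon L_2(\mu_1^{\otimes n})\to L_2(\mu_k^{\otimes n})$ by
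\[
Ag(y)=\E\Big[g(x^1)\prod_{1<j<k}f_j(x^j)\ \Big|\ x^k=y\Big].
\]
By~\eqref{eq:corr}, $\|Af\|_2\geq\eps$. By~\eqref{eq:jensen}, $\ip{(A^*A)^mf}{f}\geq\eps^{2m}$.

A \emph{path} is a random sequence of atoms $a^{(1)},\dots,a^{(2m)}$, generated as follows. Take $a^{(1)}\sim\mu$. Then sample $a^{(s)}\sim\mu$ conditioned on agreeing with $a^{(s-1)}$ in entry $k$ if $s$ is even, and in entry $1$ if $s$ is odd. Sample an independent path for each $i\in[n]$, and let $x^{j,s}\in\Sigma_j^n$ collect the $j$th entries of the $s$th atoms. Expanding the real number $\ip{(A^*A)^mf}{f}$ gives
\begin{equation}\label{eq:path}
\E\Big[f(x^{1,1})\overline{f(x^{1,2m})}\prod_{1<j<k}\ \prod_{s=1}^mf_j(x^{j,2s-1})\overline{f_j(x^{j,2s})}\Big]\geq\eps^{2m}.
\end{equation}
Every possible path has probability at least $\alpha^{2m}=2\beta$. Let $\pi_0$ be the law of the endpoints $(a^{(1)}_1,a^{(2m)}_1)$. Both of its marginals are $\nu$. Two steps of a path can move the first entry to any symbol that shares a neighbour with it in $\supp(\mu_{1,k})$, including itself. By connectivity, $\pi_0(a,b)\geq2\beta$ for all $a,b\in\Sigma$.

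All constant paths $(a,\dots,a)$ with $a\in\supp(\mu)$ are possible. So the law of a path is a mixture in which, with probability $\beta$, we take a constant path with $a\sim\mu$. Let $I\subseteq_\beta[n]$ be the coordinates that use this component. Fix the paths outside $I$, and call their endpoints $z,z'\in\Sigma^{\overline I}$. The conditional expectation in~\eqref{eq:path} is then a $(k-1)$-wise correlation of $1$-bounded functions over $\mu_{-k}^I$. The first of these functions is
\[
\Phi=f_{\overline I\to z}\cdot\overline{f_{\overline I\to z'}} .
\]
By $\mathsf A_{k-1}$ and Jensen's inequality, $\E_{I,z,z'}\Stab_{1/2}(\Phi)\geq\eps^C$.

We now rewrite this expectation. With $x\sim\nu^I$ and $y$ a $\frac12$-correlated copy of $x$,
\[
\Stab_{1/2}(\Phi)=\E\big[f(x,z)f(y,z')\,\overline{f(y,z)f(x,z')}\big].
\]
Hence $\E\Stab_{1/2}(\Phi)=\E[(f\otimes f)(U)\overline{(f\otimes f)(U')}]$, where the pairs $(U_i,U_i')\in\Sigma^2\times\Sigma^2$ are independent and have the following law. With probability $\beta/2$, we have $U_i\sim\nu\otimes\nu$ and $U_i'$ is the reverse of $U_i$. Otherwise $U_i'=U_i$, and this case has the mass function $\pi_0-\frac\beta2\nu_=$, where $\nu_=$ is the law of $(a,a)$ for $a\sim\nu$. Define $\pi$ by
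\[
(1-\beta)\pi=\pi_0-\tfrac\beta2\nu_=-\tfrac\beta2\,\nu\otimes\nu .
\]
Then $\pi\geq\beta$ pointwise, and both of its marginals are $\nu$. The law of $(U_i,U_i')$ can now be described as follows. With probability $1-\beta$, take $U_i=U_i'\sim\pi$. With probability $\beta$, put $i$ in $K$, take $U_i\sim\nu\otimes\nu$, and let $U_i'$ be $U_i$ or its reverse with equal probability. Given $K$, and given the common value $(z,z')$ of $U$ and $U'$ outside $K$, the expectation is $\kappa_K(z,z')$.
\end{proof}

\subsection{Making the Restrictions Independent}
\begin{lemma}\label{lem:decouple}
For $\pi$ as in Lemma~\ref{lem:path} and $\theta$ as in Lemma~\ref{lem:hyper},
\[
\E_{K\subseteq_\beta[n]}\ \E_{(z,z')\sim\pi^{\overline K}}\kappa_K(z,z')\leq\phi_f(\beta/2)^{\theta/2}.
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:phase}, after rescaling vectors, there is a finite family $W$ in $L_2(\Sigma,\nu)$ with $\Pi=\sum_{w\in W}(ww^*)^{\otimes2}$. Fix $K$. For $w\in W^K$, put $G_w(z)=|\ip{f_{\overline K\to z}}{\bigotimes_{i\in K}w_i}|^2\geq0$. Then
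\[
\kappa_K(z,z')=\sum_{w\in W^K}G_w(z)G_w(z').
\]
Lemma~\ref{lem:hyper} and H\"older's inequality give
\[
\E_{(z,z')\sim\pi^{\overline K}}\kappa_K(z,z')\leq\sum_w\|G_w\|_1^\theta\|G_w\|_2^{2-\theta}\leq\Big(\sum_w\|G_w\|_1^2\Big)^{\theta/2}\Big(\sum_w\|G_w\|_2^2\Big)^{1-\theta/2}.
\]
The last sum equals $\E_z\kappa_K(z,z)$, which is at most $1$ because $f$ is $1$-bounded. As $G_w\geq0$, the sum $\sum_w\|G_w\|_1^2$ is the expectation of $\kappa_K(z,z')$ over \emph{independent} $z,z'\sim\nu^{\overline K}$. This expectation is $\ip{(\Pi^{\otimes K}\otimes\Id)(f\otimes f)}{f\otimes f}$, and by~\eqref{eq:phi} its average over $K$ is $\phi_f(\beta/2)$. The lemma follows from the concavity of $t\mapsto t^{\theta/2}$.
\end{proof}

\subsection{Raising the Swap Rate}
\begin{lemma}\label{lem:double}
If $\|f\|\leq1$ and $0<p\leq1/2$, then $\swap(f)\geq\phi_f(p)^{2/p}$.
\end{lemma}
\begin{proof}
We first show that
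\begin{equation}\label{eq:double}
\phi_f(2p-p^2)\geq\phi_f(p)^2 .
\end{equation}
Write $\|\cdot\|_F$ for the Frobenius norm, and $\widetilde M_J$ for $M_J$ tensored with the identity on additional coordinates. The operator $B=\E_{J\subseteq_p[n]}\widetilde M_J$ on $V^{\otimes n}$ satisfies $\ip{Bf}{f}=\phi_f(p)$. So for independent $J,J'\subseteq_p[n]$,
\[
\phi_f(p)^2\leq\|Bf\|^2=\E_{J,J'}\tr\big(Z\,M_{J\cup J'}\big),\qquad\text{where }Z=\widetilde M_J\widetilde M_{J'}\text{ acts on }V^{\otimes(J\cup J')}.
\]
Let $Y$ and $Y'$ be the partial traces of $M_J^2$ and $M_{J'}^2$ down to the coordinates $J\cap J'$. They are PSD, so
\[
\|Z\|_F^2=\tr\big(\widetilde M_J^2\widetilde M_{J'}^2\big)=\tr(YY')\leq\tr(Y)\tr(Y')=\|M_J\|_F^2\|M_{J'}\|_F^2 .
\]
Two applications of Cauchy--Schwarz now give
\[
\phi_f(p)^2\leq\E_{J,J'}\big[\|M_{J\cup J'}\|_F\|M_J\|_F\|M_{J'}\|_F\big]\leq\phi_f(2p-p^2)^{1/2}\,\phi_f(p),
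\]
which proves~\eqref{eq:double}.

Put $p_j=1-2^{-2^{-j}}$. Then $p_0=1/2$, $2p_{j+1}-p_{j+1}^2=p_j$ and $p_j\leq2^{-j}$. Let $j$ be minimal with $2^{-j}\leq p$, so that $2^j\leq2/p$. By~\eqref{eq:double} and the monotonicity of $\phi_f$,
\[
\swap(f)=\phi_f(p_0)\geq\phi_f(p_j)^{2^j}\geq\phi_f(p)^{2/p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:toswap}]
Lemmas~\ref{lem:path} and~\ref{lem:decouple} give $\phi_f(\beta/2)\geq\eps^C$. Apply Lemma~\ref{lem:double} with $p=\beta/2$.
\end{proof}

\section{From Product Functions to Embeddings: Proof of Theorem~\ref{thm:main}}\label{sec:embed}
Let $\mu$ be as in Theorem~\ref{thm:main}. All of its marginals on two coordinates are embedding-free, and hence connected. So, after permuting the coordinates, Lemma~\ref{lem:toswap} applies to each of the $k$ functions.

\subsection{Replacing a Function by a Product Function}
Fix $t\in[k]$ and $1$-bounded functions $f_j$ for $j\neq t$. Their \emph{dual function} is the $1$-bounded function
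\[
F(x)=\E\Big[\prod_{j\neq t}\overline{f_j(x^j)}\ \Big|\ x^t=x\Big].
\]
Placing a function $g$ in position $t$ of $\Lambda$ gives $\ip gF$. For a unimodular product function $w$ on $\Sigma_t^n$, define
\[
\Gamma_t(w)=\E_{J\subseteq_{1/2}[n]}\ \E_{z\sim\mu^{\overline J}}\ \Big|\E_{x\sim\mu^J}\Big[w_J(x^t)\prod_{j\neq t}(f_j)_{\overline J\to z^j}(x^j)\Big]\Big| .
\]

\begin{lemma}\label{lem:replace}
In this setting:
\begin{enumerate}
\item Every unimodular product function $w$ satisfies $\Stab_{1/2}(F\overline w)\leq\Gamma_t(w)$.
\item If~\eqref{eq:corr} holds for some $1$-bounded $f_t$, then some unimodular product function $w$ satisfies $\Stab_{1/2}(F\overline w)\geq\eps^C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Stab_{1/2}(F\overline w)=\ip{\T_{1/2,w}F}{F}$, which is the value of $\Lambda$ with $\T_{1/2,w}F$ in position $t$. Expand $\T_{1/2,w}F$ by~\eqref{eq:restrict} and condition on the coordinates outside $J$. The factor $F^J$ becomes a constant of absolute value at most $1$, and the first item follows.

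For the second item, $\|F\|_2\geq|\ip{f_t}{F}|\geq\eps$. Placing $F$ in position $t$ therefore gives correlation $\|F\|_2^2\geq\eps^2$. Apply Lemma~\ref{lem:toswap} and Corollary~\ref{cor:unimod} to $F$.
\end{proof}

\subsection{Product Functions That Are Far from Embeddings}
A \emph{circle embedding} is a tuple of unimodular functions $P^j\colon\Sigma_j\to\C$ with $\prod_jP^j(a_j)=1$ for all $a\in\supp(\mu)$. These tuples form a non-empty compact set. For unimodular $u\colon\Sigma_k\to\C$, let $\dist(u)\in[0,1]$ be the minimum of $D(u,P^k)$ over all circle embeddings.

\begin{lemma}\label{lem:rigid}
All unimodular $u^j\colon\Sigma_j\to\C$ satisfy $\big|\E_{a\sim\mu}\prod_ju^j(a_j)\big|\leq1-c\cdot\dist(u^k)$.
\end{lemma}
\begin{proof}
Multiply $u^1$ by a unimodular constant so that the expectation equals $1-\gamma$ with $\gamma\in[0,1]$. We need $\dist(u^k)\leq C\gamma$, and we may assume that $\gamma$ is smaller than a constant of our choice. Since $\E|\prod_ju^j(a_j)-1|^2=2\gamma$, every atom satisfies $|\prod_ju^j(a_j)-1|\leq\sqrt{2\gamma/\alpha}$.

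Write $u^j=e^{2\pi\mathbf i\vartheta^j}$ with $\vartheta^j$ real. Let $M$ be the integer matrix that maps $\vartheta=(\vartheta^1,\dots,\vartheta^k)$ to the vector $(\sum_j\vartheta^j(a_j))_{a\in\supp(\mu)}$. Then $M\vartheta=b+e$, where $b$ is an integer vector and $\|e\|_\infty\leq C\sqrt\gamma$.

The real column space of $M$ is the common kernel of finitely many integer linear forms. So integer vectors outside it are at distance at least $c$ from it. For small $\gamma$, it follows that $b$ lies in the column space, and hence so does $e$. Thus $e=M\xi$ for some $\xi$ with $\|\xi\|_\infty\leq C\sqrt\gamma$. The constants are uniform because there are finitely many possible supports for given $k$ and $m$.

Now $P^j=e^{2\pi\mathbf i(\vartheta^j-\xi^j)}$ is a circle embedding, and $D(u^k,P^k)\leq\|u^k-P^k\|_2^2\leq C\gamma$.
\end{proof}

\begin{lemma}\label{lem:far}
For all $n$, all $1$-bounded $f_1,\dots,f_{k-1}$ and all unimodular product functions $u$ on $\Sigma_k^n$,
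\[
|\Lambda(f_1,\dots,f_{k-1},u)|\leq\exp\Big(-c\sum_i\dist(u_i)\Big).
\]
\end{lemma}
\begin{proof}
We show by induction on $t=0,\dots,k-1$ that the bound holds, with a constant $c_t\in(0,1]$, whenever $f_{t+1},\dots,f_{k-1}$ are unimodular product functions. For $t=0$, the correlation factors over the coordinates and Lemma~\ref{lem:rigid} applies.

Let $t\geq1$, and let $\eps>0$ be the left side. Lemma~\ref{lem:replace}, applied in position $t$, gives $w$ with $\Gamma_t(w)\geq\eps^C$. A restriction of a unimodular product function is the product of the remaining factors, up to a unimodular constant. So each inner correlation in $\Gamma_t(w)$ has unimodular product functions in positions $t,\dots,k$, and the induction hypothesis gives
\begin{equation}\label{eq:avgJ}
\Gamma_t(w)\leq\E_{J\subseteq_{1/2}[n]}e^{-c_{t-1}\sum_{i\in J}\dist(u_i)}=\prod_i\frac{1+e^{-c_{t-1}\dist(u_i)}}2\leq e^{-\frac{c_{t-1}}4\sum_i\dist(u_i)} .
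\end{equation}
The last step uses $e^{-x}\leq1-x/2$ for $x\in[0,1]$. We may take $c_t=c_{t-1}/(4C)$.
\end{proof}

\subsection{Finishing the Proof}
\paragraph{Finding the embedding function.}
Assume~\eqref{eq:corr}, and let $F$ be the dual function in position $k$. By Lemma~\ref{lem:replace}, there is a unimodular product function $u$ with
\[
\eps^C\leq\Stab_{1/2}(F\overline u)\leq\Gamma_k(u).
\]
Bounding each inner correlation of $\Gamma_k(u)$ by Lemma~\ref{lem:far}, and averaging as in~\eqref{eq:avgJ}, we get $\sum_i\dist(u_i)\leq C\log(1/\eps)$. For each $i$, choose a circle embedding $(P^1_i,\dots,P^k_i)$ that attains $\dist(u_i)$, and put $P^j(x)=\prod_iP^j_i(x_i)$. Lemma~\ref{lem:move} gives $\Stab_{1/2}(F\overline{P^k})\geq\eps^C$. By Lemma~\ref{lem:replace} again,
\[
\Gamma_k(P^k)\geq\eps^C .
\]

\paragraph{Going back to $f_1$.}
On the support of $\mu^J$ we have $P^k_J(x^k)=\prod_{j<k}\overline{P^j_J(x^j)}$. Up to a unimodular constant, the inner correlation in $\Gamma_k(P^k)$ is therefore the correlation over $\mu_{-k}^J$ of the functions $(f_j\overline{P^j})_{\overline J\to z^j}$ for $j<k$. By $\mathsf A_{k-1}$ and Jensen's inequality,
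\[
\eps^C\leq\E_{J,z}\Stab_{1/2}\big((f_1\overline{P^1})_{\overline J\to z^1}\big)=\Stab_{3/4}(f_1\overline{P^1}).
\]
The equality holds because on both sides each coordinate is resampled with probability $1/4$. Fact~\ref{fact:rate} now gives $\Stab_{1/2}(f_1\overline{P^1})\geq\eps^C$.

\paragraph{The group.}
Fix $a^\star\in\supp(\mu)$. Let $H$ be the Abelian group with generators $\sigma_j(a)$, for $j\in[k]$ and $a\in\Sigma_j$, and with the relations
\[
\sum_j\sigma_j(a_j)=0\quad\text{for }a\in\supp(\mu),\qquad\qquad\sigma_j(a_j^\star)=0\quad\text{for }j\in[k].
\]
Then $(\sigma_1,\dots,\sigma_k)$ is an embedding of $\mu$. For each $i$, the assignment $\sigma_j(a)\mapsto P^j_i(a)/P^j_i(a^\star_j)$ respects the relations, so it defines a character $\chi_i\in\widehat H$. The function $P(x)=\prod_i\chi_i(\sigma_1(x_i))$ is a unimodular constant times $P^1$, which proves~\eqref{eq:main}.

If $H$ is infinite, it has a non-zero homomorphism to $\Z$. Composing it with the $\sigma_j$ gives an embedding that vanishes at $a^\star$ but not everywhere, and is thus non-trivial. So if no such embedding exists, $H$ is finite. Its size is then bounded in terms of $k$ and $m$, since it depends only on the support and on $a^\star$. If $\mu$ is embedding-free, then every $\sigma_j$ is constant and hence zero, so $H=\{0\}$.

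\paragraph{The low-degree function.}
Put $g=f_1\overline P$, $\delta=\eps^C$ and $d=\lceil\log_2(1/\delta)\rceil$. By~\eqref{eq:main},
\[
\delta\leq\|g^{\leq d}\|_2^2+2^{-d-1}\leq\|g^{\leq d}\|_2^2+\delta/2 .
\]
So $L=g^{\leq d}/\|g^{\leq d}\|_2$ satisfies $\ip{f_1}{LP}=\|g^{\leq d}\|_2\geq\sqrt{\delta/2}$. For $\eps\leq1/2$, this gives the stated bounds after increasing $C$. This completes the inductive step, and with it the proof of Theorem~\ref{thm:main}.\qed

\section{Sets Without Restricted Patterns: Proof of Theorem~\ref{thm:app}}
We follow the density increment strategy of~\cite{BKLM6}. Theorem~\ref{thm:main} makes each increment polynomial in the density, and this saves one logarithm. Let $m=|\Sigma|$, let $\mu$ be uniform on $Q$, and let $\alpha=1/|Q|$. By connectivity, $Q$ contains a non-constant tuple, so $|Q|>m$.

A \emph{subspace} of dimension $t$ is given by $t$ disjoint non-empty blocks of coordinates and a fixing of all other coordinates. It consists of the points that agree with the fixing and are constant on each block, and we identify it with $\Sigma^t$. Since $Q$ contains the constant tuples, a $Q$-free set stays $Q$-free inside every subspace.

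\subsection{Overwriting a Few Coordinates}
Estimates of the following type appear in~\cite{Polymath}.

\begin{lemma}\label{lem:overwrite}
Let $\nu$ give each symbol probability at least $\alpha$, and let $B\subseteq[n]$ have $|B|\geq2r$. Sample $x\sim\nu^{\otimes n}$, a uniform sequence of distinct $i_1,\dots,i_r\in B$, and $y\in\Sigma^r$ from any distribution, all independently. Overwrite each $x_{i_s}$ by $y_s$. The result is within statistical distance $r/\sqrt{\alpha|B|}$ of $\nu^{\otimes n}$.
\end{lemma}
\begin{proof}
We may fix $y$ and overwrite one coordinate at a time. At step $s$, condition on $i_1,\dots,i_{s-1}$. The $b\geq|B|/2$ other coordinates of $B$ are independent with law $\nu$. Overwriting a random one of them by $y_s$ multiplies their density by $\#\{i:x_i=y_s\}/(b\,\nu(y_s))$, where $i$ ranges over these coordinates. This factor has mean $1$ and variance at most $1/(\alpha b)$. So each step changes the distribution by at most $1/\sqrt{\alpha|B|}$.
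\end{proof}

\subsection{The Density Increment}
\begin{lemma}\label{lem:increment}
There are $c_1\in(0,1)$ and $c_2,C_1>0$ such that the following holds for large $n$. If $A\subseteq\Sigma^n$ is $Q$-free and has density $a\geq1/\log n$, then $A$ has density at least $a+c_2a^{C_1}$ in some subspace of dimension at least $n^{c_1}$.
\end{lemma}
\begin{proof}
Take $C$ from Theorem~\ref{thm:main}, and put
\[
\eps=\frac{a^k}{k2^{k+1}},\qquad\delta=\eps^C,\qquad\eta=\frac\delta{20k},\qquad N=\lfloor n^{1/4}\rfloor,\qquad t=\lceil n^{c_1}\rceil,
\]
where $c_1$ is small in terms of $m$. Since $\eta\geq(\log n)^{-O(1)}$, errors of size $n^{-\Omega(1)}$ are $o(\eta)$. Suppose, for a contradiction, that $A$ has density at most $a+\eta$ in every subspace of dimension at least $t$.

\paragraph{Changing the measure.}
Choose a uniform set $I\subseteq[n]$ of size $N$ and fix the other coordinates uniformly at random. Let $A'\subseteq\Sigma^I$ be the restriction of $A$, and put $a_j=\mu_j^I(A')$. By Lemma~\ref{lem:overwrite}, $\E[a_j]=a+o(\eta)$.

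The distribution $\mu_j$ is a mixture that gives weight $\alpha$ to the uniform distribution. So $\mu_j^I$ is a mixture of uniform distributions on subspaces whose dimension is binomial with parameters $N$ and $\alpha$. This dimension is at least $t$ except with probability $o(\eta)$, and therefore $a_j\leq a+2\eta$ always. The sum $\sum_j(a+2\eta-a_j)$ thus has non-negative terms and mean at most $3k\eta$. Fix a restriction for which $a_j\geq a-3k\eta\geq a/2$ for all $j$.

\paragraph{Applying Theorem~\ref{thm:main}.}
As $A'$ is $Q$-free, $\Lambda(1_{A'},\dots,1_{A'})\leq(m/|Q|)^N=o(\eta)$. On the other hand, $\prod_ja_j\geq(a/2)^k$. Replace the indicators by their means one at a time. For some $j$, the function $f=1_{A'}-a_j$ appears in position $j$ of a correlation of $1$-bounded functions with absolute value at least $\eps$. Put $\nu=\mu_j$. By Theorem~\ref{thm:main} and~\eqref{eq:restrict}, some unimodular product function $P$ satisfies
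\begin{equation}\label{eq:local}
\E_{J\subseteq_{1/2}I}\ \E_{z\sim\nu^{I\setminus J}}\Big|\E_{x\sim\nu^J}(f\overline P)(x,z)\Big|\geq\delta .
\end{equation}
We condition on $|J|\geq N/3$, which changes all averages by $o(\eta)$.

\paragraph{Making $P$ nearly constant.}
Write $P_i=e^{2\pi\mathbf i\vartheta_i}$ with $\vartheta_i\in(\mathbb{R}/\Z)^\Sigma$, and use the $\ell_\infty$ distance on this torus. By the pigeonhole principle, there are a point $\vartheta$ and a set $B\subseteq J$ of size at least $N/(3t^{(2m+2)m})$ such that $\vartheta_i$ is within $t^{-2m-2}$ of $\vartheta$ for all $i\in B$. By Dirichlet's theorem, there is $1\leq q\leq t^{2m}$ such that $q\vartheta$ is within $t^{-2}$ of $0$.

Choose $t$ random disjoint blocks of size $q$ inside $B$. Fix the rest of $J$ according to $\nu$, and fix $I\setminus J$ to $z$. This defines a random subspace $W$ of dimension $t$. The sum of the $\vartheta_i$ over a block is within $2t^{-2}$ of $0$, so on $W$ the function $P$ is within $O(1/t)$ of a unimodular constant. Given $J$ and $z$, Lemma~\ref{lem:overwrite} shows that a uniform point of the random subspace $W$ is within statistical distance $O(tq/\sqrt{|B|})$ of $(x,z)$ with $x\sim\nu^J$. For small $c_1$, this distance is $n^{-\Omega(1)}$.

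Let $\Delta(W)$ be the average of $f$ over $W$. By~\eqref{eq:local} and the triangle inequality, $\E|\Delta(W)|\geq\delta-o(\eta)$. Since $f$ has mean $0$ under $\nu^I$, we also have $\E[\Delta(W)]=o(\eta)$. Hence some $W$ has $\Delta(W)\geq\delta/3$. The density of $A$ in this subspace is at least $a-3k\eta+\delta/3>a+\eta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}]
By increasing $K$ we may assume that $n$ is large. Suppose that $A$ is $Q$-free and has density $a\geq K(\log\log n)^{-1/C_1}$. After $s$ applications of Lemma~\ref{lem:increment}, the dimension is at least $n^{c_1^s}$. For $s\leq\log\log n/(2\log(1/c_1))$, this is at least $\exp(\sqrt{\log n})$, so the lemma can be applied again. Each application raises the density by at least $c_2K^{C_1}/\log\log n$. For large $K$ the density eventually exceeds $1$, which is impossible.
\end{proof}

\end{document}
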